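\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\FFF}{{\mathcal F}}
\newcommand{\LLL}{{\mathcal L}}
\newcommand{\SSS}{{\mathcal S}}
\newcommand{\UUU}{{\mathcal U}}
\newcommand{\YYY}{{\mathcal Y}}
\newcommand{\hY}{{\widehat{\mathcal Y}}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\Spl}{\operatorname{Spl}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\pr}{\operatorname{pr}}
\renewcommand\phi{\varphi}

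\title[Moduli curves on Fano threefolds]{One-dimensional moduli spaces of sheaves\\ on Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Iliev and Markushevich identified a moduli space of rank-2 bundles on the
prime Fano threefold of genus 7 with the dual curve of the threefold. We
determine, up to birational equivalence, all the curves that occur as
generically unobstructed components of moduli of stable sheaves, of any rank
and any Chern classes, on a Fano threefold with Picard number 1 and very ample
anticanonical class. Each of them is a component either of the curve of lines
or of the dual curve, which exists for five families of threefolds. The proof
rests on the Hodge--Riemann relations for a K3 fibration over a net of
anticanonical surfaces.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

A handful of curves are known to be moduli spaces of sheaves on Fano
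threefolds with Picard number 1. We work over $\CC$ and write $X_{2g-2}$ for a
smooth prime Fano threefold of genus $g$, and $V_k$ for a smooth one of index 2
and degree $k$. Every $X_{2g-2}$ carries a curve $\tau(X)$ of lines, which
parametrizes their ideal sheaves. In five families there is a second curve
$\Gamma(X)$, which we call the \emph{dual curve}. For $V_4$ it is the genus-2
curve of spinor bundles \cite{BO}. For $X_{12}$ it is the orthogonal linear
section of the spinor tenfold; Iliev and Markushevich \cite{IM} proved that it
is the moduli space $M_X(2;1,5)$ when $X$ is generic. For $X_{16}$ it is a
plane quartic \cite{IR}, and for $X_{18}$ a curve of genus 2 parametrizing
bundles of rank 3 \cite{Kuz}, \cite{KR}. For $X_8$ it is a double cover of the
Hesse septic \cite{BF}.

The same curves reappear for other Chern classes. For example, $M_X(2;1,3)$ is
the curve of lines when $X$ is a quartic \cite{BF}. All these identifications
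concern one small rank at a time and use the particular geometry of the bundles
involved. As the rank varies, infinitely many Chern characters, distinct even up
to twist, have expected dimension 1, and one may ask which further curves they
produce. We prove that they produce none.

By a \emph{moduli curve} of $X$ we mean a one-dimensional irreducible component
of a moduli space of Gieseker stable torsion-free sheaves on $X$ whose general
member $E$ satisfies $\Ext^2(E,E)=0$. Equivalently, it is a generically reduced
component whose dimension and expected dimension are both 1. Lines are
understood in the anticanonical embedding, so $\tau(X)$ is empty when the index
of $X$ is at least 2. We declare $\Gamma(X)$ to be empty outside the five
families above.

\begin{theorem}\label{main}
Let $X$ be a smooth Fano threefold with $\Pic X\simeq\ZZ$ and $-K_X$ very
ample. Then every moduli curve of $X$, of any rank and with any Chern classes,
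is birational to an irreducible component of $\tau(X)$ or of $\Gamma(X)$.
\end{theorem}

No genericity is required of $X$. Family by family, the possibilities are the
components of the following curves.

\medskip
\begin{center}
\begin{tabular}{l|l}
$X$ & moduli curves\\ \hline
$\PP^3$, the quadric, $V_2$, $V_3$, $V_5$ & none\\
$V_4$ & the curve of genus 2\\
$X_4$, $X_6$, $X_{10}$, $X_{14}$, $X_{22}$ & $\tau(X)$\\
$X_8$ & $\tau(X)$, the double cover of the septic\\
$X_{12}$ & $\tau(X)$, the curve of genus 7\\
$X_{16}$ & $\tau(X)$, the plane quartic\\
$X_{18}$ & $\tau(X)$, the curve of genus 2
\end{tabular}
\end{center}
\medskip

For $X_{12}$ one has $\tau(X)\simeq W^1_5(\Gamma(X))$ by \cite{IM2}. Thus the
curve of \cite{IM} and its Brill--Noether curve account for all the moduli
curves of this threefold. The theorem does not say which Chern classes carry a
moduli curve. Its hypothesis on $-K_X$ excludes $V_1$, the sextic double solid
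and the double quadric.

One special case was accessible before. If a complete curve of sheaves defines
a fully faithful functor into $D^b(X)$, then its Jacobian is a factor of the
intermediate Jacobian \cite{BB}. In general this argument is unavailable,
because distinct members of a moduli curve may have nonzero Ext groups, as
incident lines do.

Our proof begins with Tyurin's restriction to an anticanonical K3 surface $S$
\cite{Ty}. It sends a moduli curve into a two-dimensional moduli space on $S$.
By Mukai's theory, the latter is either $S$ or a single dual K3 surface, of the
kind constructed in \cite{IM} for genus 7. When $S$ varies, a sheaf on $X$
becomes a rational section of a K3 fibration. This point of view is familiar
from the work of Thomas \cite{Th} and Bridgeland--Maciocia \cite{BM} on
fibrations over a curve. The difficulty is to bound the height of the section
independently of the rank.

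We let $S$ vary in a net, so that the sections are surfaces in a fourfold. The
vanishing of $\Ext^2$ implies that two general members of a moduli curve have no
nonzero maps between their restrictions to \emph{any} surface of the net. We
deduce that the section is a component of an effective cycle of
self-intersection zero. The Hodge--Riemann relations then force it to be one of
the obvious sections. Since we have no control over the stability of the
restrictions to special surfaces, the intersection number is computed on the
non-separated space of simple sheaves.

In Section \ref{nets}, we describe the K3 fibrations associated to a net and
prove that their fibers have only rational double points. In Section
\ref{restr}, we restrict sheaves to the surfaces of the net. In Section
\ref{mapphi}, we compare the resulting space of simple sheaves with one of the
fibrations. Section \ref{square} contains the computation of the
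self-intersection and the height bound. Theorem \ref{main} is proved in Section
\ref{proofMT}.

\section{Anticanonical nets and their duals}\label{nets}

Let $X$ be as in Theorem \ref{main}, embedded by $|-K_X|$. We use the
classification of such threefolds \cite{IP}, \cite{Mu3}. Denote by $S_\sigma$
the surface corresponding to $\sigma\in|-K_X|$.

\begin{lemma}\label{An}
Outside a subset of codimension at least $3$ in $|-K_X|$, the surface
$S_\sigma$ has only singularities of type $A_n$.
\end{lemma}

\begin{proof}
Let $I$ be the variety of pairs $(x,\sigma)$ with $x\in\Sing S_\sigma$. If
$(\xi,\sigma')$ is a tangent vector to $I$, then $\sigma'(x)=0$ and
$d\sigma'(x)$ lies in the image of the Hessian of $\sigma$ at $x$. Where the
Hessian has corank at least 2, this imposes at least 3 conditions on $\sigma'$.
By generic smoothness, the corresponding locus in $|-K_X|$ has codimension at
least 3.

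In the same way, a general tangent space to a family of surfaces singular along
a curve consists of sections vanishing on that curve. Such a family has
codimension at least 3, unless the curve is a line. The lines on $X$ depend on at
most one parameter \cite{IP}, and being singular along a given line imposes at
least 4 conditions, so the bound holds in that case too. Finally, an isolated
singularity of corank at most 1 is of type $A_n$.
\end{proof}

By Moishezon's theorem \cite{Mo}, the restriction $\Pic X\to\Pic S_\sigma$ is an
isomorphism for very general $\sigma$. Fix a very general net
$B\simeq\PP^2\subset|-K_X|$, and let $\SSS\subset X\times B$ be the total space
of the net. It is smooth. Its fibers over $B$ have only rational double points,
and the geometric generic fiber has Picard number 1. The net has finitely many
base points.

We now define the dual curve $\Gamma=\Gamma(X)$ and the dual family
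$\check\SSS\to B$, with fibers $\check S_\sigma$.

\subsection*{The threefolds $V_4$, $X_{12}$, $X_{16}$, $X_{18}$}
Here $X$ is cut out by a subspace $W_X$ of a space $W$ of equations, and
$W/W_X=H^0(-K_X)$. For $V_4$, $W$ is the space of quadrics on $\PP^5$. In the
other three cases it is the space of linear forms on the spinor tenfold, on
$LG(3,6)$, and on the adjoint variety of $G_2$ respectively.

Let $\check\Sigma\to\PP(W)$ be the embedding of the projectively dual variety for
$X_{12}$ and $X_{16}$, and the double cover branched along the dual sextic
hypersurface for $V_4$ and $X_{18}$. The variety $\check\Sigma$ is a local complete
intersection, smooth in codimension 2. The preimage $\Gamma$ of $\PP(W_X)$ is a
smooth curve, of genus $2,7,3,2$ respectively, with
$\omega_\Gamma=\OOO_\Gamma(1)$; see \cite[Section 6]{Kuz} and
\cite[Appendix B]{KPS}.

Let $\check S_\sigma$ be the preimage of $\PP(W_X+\sigma)$, and let $Z$ be the
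preimage of the span of all these spaces for $\sigma\in B$. Then $Z$ is a
fourfold, smooth along $\Gamma$, with $\omega_Z=\OOO_Z(-2)$. We let $\check\SSS$
be the blowup of $Z$ along $\Gamma$. It is flat over $B$, with fibers
$\check S_\sigma$ and exceptional divisor $\Gamma\times B$. The general fiber is
smooth by Bertini's theorem.

\subsection*{The threefold $X_8$}
Here $X$ is the base locus of a net $\Pi$ of quadrics in $\PP^6$. The singular
quadrics form the Hesse septic $\Delta\subset\Pi$. All but finitely many of them
have rank 6, and the vertex $x_q$ of such a quadric $q$ is not on $X$ \cite{B}.
The two families of 3-planes on $q$ define a double cover $\Gamma$ of $\Delta$.

Let $q^\vee(\sigma)$ be the discriminant of the restriction of $q$ to the
hyperplane $\sigma$. It has bidegree $(6,2)$, and we let $\check\SSS$ be the
double cover $t^2=q^\vee(\sigma)$ of $\Pi\times B$. Its general fiber is a smooth
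double plane. If $q$ has rank 6, then $q^\vee(\sigma)=c\,\sigma(x_q)^2$, where $c$
is the discriminant of the form induced on $\CC^7/x_q$. The two square roots of
$q^\vee$ therefore correspond to the two points of $\Gamma$ over $q$.

Since $B$ is general, it has the following properties.
\begin{itemize}
\item[(G1)] For $q\notin\Delta$, the form $q^\vee|_B$ has rank at least 2.
\item[(G2)] For general $q$ in any component of $\Delta$, the equation
$\sigma(x_q)=0$ defines a line in $B$, and $q|_\sigma$ has rank 5 for general
$\sigma$ on this line.
\end{itemize}
For (G1), note that a nondegenerate form restricts with rank at most 1 on a
subset of codimension 3 in $G(3,7)$, whereas $\dim\Pi=2$.

\subsection*{The two models}
By a \emph{model} we mean one of the families $\SSS$, $\check\SSS$, denoted
$\pi:\YYY\to B$, with fibers $Y_\sigma$. A model has a natural morphism $\psi$ to
$X$, $Z$ or $\Pi$. Put $H=\psi^*\OOO(1)$ and $h=\pi^*\OOO_B(1)$. The class $H$ is
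nef and $\pi$-ample. By adjunction, in every case
\begin{equation}\label{omega}
\omega_{\YYY/B}\simeq\pi^*\OOO_B(1).
\end{equation}
Let $\delta=H^2h^2$ be the degree of the fibers. Then
\begin{equation}\label{numbers}
(H^3h,\ H^4)=
\begin{cases}
(\delta,0)&\text{for }\SSS,\\
(\delta,\delta)&\text{for }\check\SSS,\ X\neq X_8,\\
(0,0)&\text{for }\check\SSS,\ X=X_8.
\end{cases}
\end{equation}

On a K3 surface $S$ with $\Pic S=\ZZ L$, $L^2=2d$, we write Mukai vectors as
$v=(r,c,s)$, with $c_1=cL$ and $v^2=2dc^2-2rs$. If $v$ is primitive and isotropic,
with $r>0$, then the moduli space $M_S(v)$ of stable sheaves is a K3 surface, and
$H^2(M_S(v),\ZZ)\simeq v^\perp/\ZZ v$ \cite{Mu2}.

\begin{proposition}\label{partners}
Let $S=S_\sigma$ satisfy $\Pic S=\Pic X$, and assume $\check S_\sigma$ smooth if it
is defined. Then each of the above surfaces $M_S(v)$ is isomorphic to $S$ or to
$\check S_\sigma$. Moreover, $\check S_\sigma$ is one of them.
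\end{proposition}

\begin{proof}
We have $d=4$ for $V_4$ and $X_8$, and $d=6,8,9$ for $X_{12},X_{16},X_{18}$. In all
the other cases $d$ is prime.

The isotropic lines are spanned by the vectors $(1,z,dz^2)$, $z\in\PP^1(\QQ)$,
where $z=\infty$ corresponds to $(0,0,1)$. The group generated by $\Gamma_0(d)$ and
$z\mapsto-1/(dz)$ acts on them through isometries that are $\pm1$ on the
discriminant group \cite[Theorem 7.1]{D}. These extend to Hodge isometries of the
Mukai lattice. By the Torelli theorem, $M_S(v)$ depends only on the orbit of $z$,
and the orbit of $\infty$ gives $S$.

The cusps of $\Gamma_0(d)$ other than $0,\infty$ are the following: none for $d$
prime; $\frac12$ for $d=4$; $\frac12,\frac13$ for $d=6$; $\frac12,\frac14$ for $d=8$;
and $\pm\frac13$ for $d=9$. The involution exchanges $0$ with $\infty$, and also the
two members of each listed pair. So there is at most one more orbit, that of
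$v_0=(2,1,d/2)$ for $d=4,6,8$ and of $v_0=(3,1,3)$ for $d=9$.

The isomorphism $M_S(v_0)\simeq\check S_\sigma$ is proved in
\cite[Example 0.9]{Mu1} for $d=4$, in \cite[Section 4]{IM} for $d=6$, in \cite{IR}
for $d=8$, and in \cite[Theorem 1.2]{KR} for $d=9$. Where it is stated for a
generic surface, it extends to ours by the Matsusaka--Mumford theorem, since both
sides specialize in smooth projective families of K3 surfaces.
\end{proof}

By the Lefschetz principle, the proposition also applies to geometric generic
fibers.

\begin{proposition}\label{RDP}
Every fiber of a model is a K3 surface with at most rational double points.
\end{proposition}

\begin{proof}
Only $\check\SSS$ needs a proof. Let $\Lambda$ be a very general line through a
given point of $B$. By Proposition \ref{partners}, the rational transcendental
variations of Hodge structure of $\SSS$ and $\check\SSS$ become isomorphic over an
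open subset of a smooth finite cover $\Lambda'\to\Lambda$.

Enlarge the cover so that $\SSS_{\Lambda'}$ has a simultaneous resolution. The local
monodromies of both families are then trivial. By \cite{Kul}, \cite{PP}, after a
further cover, $\check\SSS_{\Lambda'}$ is bimeromorphic to a smooth proper family
$\pi':\YYY'\to\Lambda'$ of K3 surfaces. Its Hodge bundle is that of
$\SSS_{\Lambda'}$, namely the pullback of $\OOO_B(1)$.

A form regular on a resolution gives a section of the dualizing sheaf, so we have an
injection
\[
\pi'_*\omega_{\YYY'/\Lambda'}\longrightarrow
\pi_*\omega_{\check\SSS_{\Lambda'}/\Lambda'} .
\]
By \eqref{omega} the two line bundles have the same degree, so this is an
isomorphism. Thus, locally over $\Lambda'$, a generator of the dualizing sheaf of
$\check\SSS_{\Lambda'}$ is a nowhere vanishing regular form on $\YYY'$.

In particular this form has no pole on the normalization. The conductor is therefore
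zero, and the Gorenstein threefold $\check\SSS_{\Lambda'}$ is normal. Moreover, it
forms with any of its fibers a pair having the same discrepancies as $\YYY'$ with a
smooth fiber. Exactly one divisor has log discrepancy $\le0$ for the latter pair, and
that log discrepancy is $0$. Hence our fiber is integral and the pair is purely log
terminal. By adjunction \cite[Section 5.4]{KM}, the fiber is normal and log terminal.
Being Gorenstein, it has only rational double points, and it is birational to a K3
surface.
\end{proof}

In particular, $\YYY$ and its base changes to smooth curves or discrete valuation
rings have Gorenstein canonical singularities, and no fiber is uniruled.

\section{Restriction to anticanonical surfaces}\label{restr}

Fix a moduli curve of $X$. We replace it by a smooth dense open subset $M$ carrying a
universal family $\{E_m\}$, which exists by Tsen's theorem, and such that
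$\Ext^2(E_m,E_m)=0$ for all $m$. Then $\Ext^i(E_m,E_m)$ has dimension $1,1,0,0$ for
$i=0,1,2,3$.

Put $F_{m,\sigma}=E_m|_{S_\sigma}$. As $E_m$ is torsion-free, this is also the derived
restriction. So the sheaves $F_{m,\sigma}$ are perfect, and they form a flat family
over $M\times B$.

\begin{lemma}\label{orth}
(i) The spaces $\Ext^i(F_{m,\sigma},F_{m,\sigma})$ have dimension $1,2,1$ for
$i=0,1,2$, and $T_mM$ injects into $\Ext^1$.

(ii) For general $(m,m')\in M\times M$, we have
$\Hom(F_{m,\sigma},F_{m',\sigma})=0$ for all $\sigma\in B$.
\end{lemma}

\begin{proof}
The restriction sequence and Serre duality give exact sequences
\begin{multline*}
\Ext^{3-i}(E_{m'},E_m)^*\to\Ext^i(E_m,E_{m'})\to\\
\Ext^i(F_{m,\sigma},F_{m',\sigma})\to\Ext^{2-i}(E_{m'},E_m)^*\to\cdots
\end{multline*}
For $m=m'$ we obtain (i). The condition $\Ext^2(E_{m'},E_m)=0$ is open and holds on
the diagonal, while $\Hom(E_m,E_{m'})=0$ for $m\neq m'$ by stability. This proves (ii).
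\end{proof}

The next lemma is a variant of \cite[Proposition 3.14]{Mu2}, and we follow Mukai's
argument.

\begin{lemma}\label{stable}
Let $S$ be a K3 surface with Picard number $1$, and $F$ a simple sheaf of positive rank
with $\ext^1(F,F)=2$. Then $F$ is stable, and $v(F)$ is primitive and isotropic.
\end{lemma}

\begin{proof}
For any sheaf $G$ we have $\ext^1(G,G)=v(G)^2+2\hom(G,G)$, so $v(F)^2=0$. Suppose that
$0\to F_1\to F\to F_2\to0$ is exact, with $F_i\neq0$ and $\Hom(F_1,F_2)=0$. Then
$\ext^1(F_i,F_i)\le2$ by \cite[Corollary 2.8]{Mu2}, and so $v(F_i)^2\le0$.

The sheaf $F$ maps onto every skyscraper sheaf, so, being simple, it contains none.
Nonzero torsion of dimension 1 would have $v^2>0$. Hence $F$ is torsion-free.

If $F$ is not semistable, take for $F_1$ its maximal destabilizing subsheaf. Writing
$v(F_i)=(r_i,c_i,s_i)$, we have $s_i\ge dc_i^2/r_i$. Therefore
\[
\chi(F_1,F_2)=r_1s_2+r_2s_1-2dc_1c_2\ \ge\
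dr_1r_2\Bigl(\frac{c_1}{r_1}-\frac{c_2}{r_2}\Bigr)^2\ \ge\ 0 .
\]
Equality throughout would make the two vectors proportional, which they are not. So
$\Hom(F_2,F_1)\neq0$, contrary to simplicity.

Thus $F$ is semistable. The Mukai vectors of its stable factors are proportional to
$v(F)$, so there are no Ext groups between nonisomorphic factors. As $F$ is
indecomposable, all the factors are isomorphic, and as it is simple, there is only one.

Finally, write $v(F)=kv$ with $v$ primitive. If $k>1$, then $F$ is orthogonal to every
member of $M_S(v)$. This is impossible, because these members are the images of the
skyscraper sheaves under a twisted Fourier--Mukai equivalence \cite[Chapter 16]{H}.
\end{proof}

Let $\Spl$ be the algebraic space of simple sheaves on the fibers of $\SSS\to B$
\cite{AK}. Our family defines a morphism $j:M\times B\to\Spl$. We write $j_m$ for the
section $j(m,\cdot)$.

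\begin{proposition}\label{space}
The image of $j$ lies in an open subspace $\UUU\subset\Spl$ of finite type which is
smooth over $B$, with geometrically irreducible two-dimensional fibers $U_\sigma$. The
line bundle $\omega_{\UUU/B}$ is the pullback of $\OOO_B(1)$.
\end{proposition}

\begin{proof}
By Lemma \ref{orth}, the completed local ring of $\Spl$ at $F_{m,\sigma}$ is a quotient
of $\widehat\OOO_{B,\sigma}[[z_1,z_2]]$ by at most one equation. Over smooth surfaces,
the fibers of $\Spl$ are smooth \cite{Mu1}. So $\Spl$ has dimension 4 at a general point
of $j_m(B)$, hence at least 4 at every point of it, and the equation is zero.

Take a quasi-compact open neighbourhood of the image of $j$ which is smooth of relative
dimension 2 and consists of perfect sheaves. Let $\UUU$ be the union of the connected
components of its fibers that meet the image of $j$. As $M$ is connected, these are the
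components meeting any one section $j_m$. Their union is open by \cite[Section 2.2]{R}.

The relative tangent space at $F$ is $\Ext^1(F,F)$. By Serre duality for perfect
complexes, the Yoneda product and the trace define on it a nondegenerate skew form. This
form takes values in $R^2\pi_*\OOO_\SSS=\OOO_B(-1)$, which proves the last assertion.
\end{proof}

The space $\UUU$ need not be proper or separated. We use intersection theory on algebraic
spaces of finite type as in \cite{F}, \cite{Kr}.

\section{The map $\phi:\UUU\dashrightarrow\YYY$}\label{mapphi}

Let $\Omega_\UUU$ and $\Omega_\YYY$ be nowhere vanishing relative 2-forms with values in
$\OOO_B(-1)$. They exist by Proposition \ref{space} and \eqref{omega}.

\begin{proposition}\label{phi}
There are a model $\YYY$ and a birational map $\phi:\UUU\dashrightarrow\YYY$ over $B$ such
that $\phi^*\Omega_\YYY$ is a nonzero constant multiple of $\Omega_\UUU$. Over a dense open
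subset $B_0\subset B$, the family $\YYY$ is smooth and $\phi$ is an open immersion.
\end{proposition}

\begin{proof}
Put $K=\CC(B)$. By Lemma \ref{stable}, $\UUU_{\overline K}$ is an open subset of a K3
surface $M_S(v)$, where $S=\SSS_{\overline K}$. The form $\Omega_\UUU$ is the restriction of
Mukai's form on this surface. By Proposition \ref{partners}, we obtain an open immersion
$\phi:\UUU_{K'}\to\YYY_{K'}$ for some model $\YYY$ and some finite Galois extension $K'/K$.
We have $\phi^*\Omega_\YYY=u\,\Omega_\UUU$ with $u\in K'^*$.

Let $B'$ be the normalization of $B$ in $K'$, and $R$ the local ring of a prime divisor of
$B'$. The order of $u$ in $R$ is the discrepancy of the special fiber of $\UUU_R$ with respect
to $\YYY_R$. It is nonnegative, since $\YYY_R$ is canonical. So $u$ is regular on $B'$, hence
constant.

It follows that the Galois conjugates of $\phi$ differ by automorphisms of
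$\YYY_{\overline K}$ preserving the 2-form. On a K3 surface with Picard number 1, such an
automorphism acts trivially on $H^2$, so it is the identity. Thus $\phi$ is defined over $K$.
\end{proof}

Let $G\subset\UUU\times_B\YYY$ be the closure of the graph of $\phi$. The projection
$p:G\to\UUU$ is projective and birational. For $F\in U_\sigma$, we regard $p^{-1}(F)$ as a
subset of $Y_\sigma$.

\begin{lemma}\label{fibers}
(i) Each fiber $p^{-1}(F)$ is a point or a connected union of rational curves. In the first
case $\phi$ is defined at $F$.

(ii) For every $\sigma\in B$, the map $\phi$ is defined at a general point of $U_\sigma$ and
maps $U_\sigma$ birationally to $Y_\sigma$.
\end{lemma}

\begin{proof}
(i) \'Etale locally on $\UUU$, the map $p$ is dominated by a sequence of blowups with smooth
centers. Its fibers are therefore rationally chain connected. They cannot be all of $Y_\sigma$,
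which is not uniruled. The second assertion is Zariski's Main Theorem.

(ii) Let $\Lambda$ be a general line through $\sigma$. The threefold $\YYY_\Lambda$ has isolated
compound Du Val singularities, so it is terminal. The birational map
$\UUU_\Lambda\dashrightarrow\YYY_\Lambda$ identifies the two forms, so the divisor $U_\sigma$ has
discrepancy zero over $\YYY_\Lambda$. Hence it is not exceptional, and it is mapped birationally
to $Y_\sigma$.

Consequently, for very general $F\in U_\sigma$, the fiber $p^{-1}(F)$ contains a very general
point of $Y_\sigma$. No rational curve of $Y_\sigma$ passes through this point, so (i) applies.
\end{proof}

For $m\in M$, let $s_m\subset\YYY$ be the closure of the rational section $\phi\circ j_m$. The map
$M_K\to\YYY_K$ is unramified by Lemma \ref{orth}, so the assignment $m\mapsto s_m$ has finite
fibers. Put
\[
C_m=G\times_{\UUU,\,j_m}B=\bigcup_{\sigma\in B}p^{-1}(F_{m,\sigma})\ \subset\ \YYY .
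\]
By Lemma \ref{fibers}(i), $\dim C_m\le2$. On the other hand, $C_m$ is \'etale locally defined in the
fourfold $G$ by two equations. Hence it has pure dimension 2, and the Gysin pullback $j_m^![G]$ is
an effective cycle in which every component of $C_m$ has positive multiplicity
\cite[Section 7.1]{F}.

One component is $s_m$. The others, which we call \emph{vertical}, lie over curves of $B$, and their
general fibers are unions of rational curves.

\section{Cycles of self-intersection zero}\label{square}

Choose a projective resolution $\mu:\hY\to\YYY$ which is an isomorphism over the smooth locus. Let
$\xi$ be a very ample class on $\hY$, and let $D_1,\ldots,D_k$ be the exceptional divisors. The
singular locus of $\YYY$ is finite over $B\setminus B_0$. So either $\mu(D_i)$ is a curve, finite
over $B$, or it is a point. We say accordingly that $D_i$ is of the \emph{first} or of the
\emph{second kind}. We keep the notation $H$, $h$ for the pullbacks of these classes to $\hY$.

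Let $\widehat G\subset\UUU\times_B\hY$ be the closure of the graph of $\hat\phi=\mu^{-1}\phi$, with
projections $\hat p$, $\hat q$. Let $J\subset\UUU$ be the indeterminacy locus of $\hat\phi$. By
Proposition \ref{phi} and Lemma \ref{fibers}(ii),
\begin{equation}\label{J}
J\text{ lies over }B\setminus B_0,\qquad
\dim(J\cap U_\sigma)\le1\ \text{ for all }\sigma .
\end{equation}

The form $\Omega_\YYY$ defines a regular twisted 4-form on $\hY$, whose pullback to $\UUU\setminus J$
vanishes nowhere. So $\hat\phi$ is \'etale on $\UUU\setminus J$. Its image meets no $D_i$: otherwise
$\hat\phi^{-1}(D_i)$ would be a divisor containing general points of some fibers $U_\sigma$, contrary
to Lemma \ref{fibers}(ii). In other words,
\begin{equation}\label{DJ}
\hat p(\hat q^{-1}(D_i))\subset J .
\end{equation}

Put $z_m=j_m^![\widehat G]\in\CH_2(\hY)$. Its cohomology class $z$ does not depend on $m$. We have
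$zh^2=1$, and $\mu_*z_m$ is the effective cycle supported on $C_m$ constructed above.

\begin{proposition}\label{zero}
(i) $z^2=0$.

(ii) $zD_ih=0$ for all $i$, and $zD_i\xi=0$ if $D_i$ is of the second kind.
\end{proposition}

\begin{proof}
(i) The space $\UUU\times_B\UUU\times_B\hY$ is smooth of dimension 8 and projective over
$\UUU\times_B\UUU$. Consider the class
\[
\zeta=\pr_{12*}\bigl(\pr_{13}^*[\widehat G]\cdot\pr_{23}^*[\widehat G]\bigr)
\in\CH_4(\UUU\times_B\UUU).
\]
Gysin pullback commutes with projective pushforward, so
\[
z_m\cdot z_{m'}=\deg\,(j_m,j_{m'})^*\zeta .
\]
The class $\zeta$ is represented by a 4-cycle supported on the set $R$ of pairs $(F,F')$ such that
$\hat p^{-1}(F)$ and $\hat p^{-1}(F')$ meet in $\hY$.

Let $N\subset\UUU\times_B\UUU$ be the closed set on which $\Hom(F,F')\neq0$. We claim that
\[
R\subset N\cup(J\times_BJ).
\]
Indeed, the space $\widehat G\times_\hY(\UUU\setminus J)$ is \'etale over $\widehat G$, so its part over
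$B_0$ is dense. This part maps into the diagonal of $\UUU\times_B\UUU$, because $\phi$ is injective
over $B_0$. Hence a pair $(F,F')\in R$ with $F'\notin J$ lies in the closure of the diagonal. The same
is true if $F\notin J$. The closure of the diagonal is contained in $N$, which proves the claim.

By \eqref{J}, $\dim J\times_BJ\le3$. So our 4-cycle is supported on $N$. By Lemma \ref{orth}(ii), the
section $(j_m,j_{m'})$ does not meet $N$ for general $(m,m')$. This proves (i).

(ii) For $\gamma\in\CH^2(\hY)$ we have $z\gamma=\deg j_m^*\hat p_*\hat q^*\gamma$. By \eqref{DJ}, the
3-cycle $\hat p_*\hat q^*D_i$ is supported on $J$. It is zero, since $\dim J\le2$. If $D_i$ is of the
second kind, the 2-cycle $\hat p_*\hat q^*(D_i\xi)$ is supported on some $J\cap U_\sigma$, so it is zero
by \eqref{J}.
\end{proof}

\begin{proposition}\label{height}
We have
\[
0\le zH^2\le\frac{H^4}{2\delta}.
\]
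If $H^4=0$, then moreover $zHh=H^3h/\delta$.
\end{proposition}

\begin{proof}
The first inequality holds because $\mu_*z_m$ is effective and $H$ is nef.

As $\YYY$ has rational singularities, $R^1\pi_*\OOO_\YYY=0$ and $R^2\pi_*\OOO_\YYY=\OOO_B(-1)$, we have
$H^2(\hY,\OOO)=0$. The fibers of $\pi$ are integral and the generic one has Picard number 1. Hence
$H^2(\hY,\RR)$ is spanned by $H,h,D_1,\ldots,D_k$. By the Hodge--Riemann relations, the intersection form
on $H^{2,2}(\hY,\RR)$ is nondegenerate, with exactly $h^{1,1}-1\le k+1$ negative eigenvalues.

Let $A\subset H^{2,2}(\hY,\RR)$ be the span of the classes
\[
h^2,\qquad D_ih\ \ (D_i\text{ of the first kind}),\qquad
D_i\xi\ \ (D_i\text{ of the second kind}).
\]
We check that $A$ is negative semidefinite of dimension $k+1$. Write an element of $A$ as
$a=ch^2+D'h+D''\xi$, where $D'$ and $D''$ are combinations of divisors of the first and second kind.
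Since $h^3$, $D'h^2$ and $D''h$ vanish, $a^2=D''^2\xi^2$.

On a general surface of class $\xi^2$, the divisors of the second kind cut out curves without common
components, all contracted by $\mu$. Their intersection matrix is negative definite. So $a^2\le0$, with
equality only if $D''=0$. Now suppose $a=0$. Then $D''=0$, and multiplying by $D'\xi$ gives $D'^2h\xi=0$.
The same argument on a general surface of class $h\xi$ yields $D'=0$, and then $c=0$.

It follows that $A^\perp$ is positive semidefinite. Otherwise $A$ could be enlarged to a negative
semidefinite subspace of dimension $k+2$.

Consider the class
\[
\gamma=\delta z-H^2 .
\]
We have $\gamma h^2=0$. Also $H^2D_i$ is numerically trivial, because $\dim\mu(D_i)\le1$. So
$\gamma\in A^\perp$ by Proposition \ref{zero}(ii). Part (i) of that proposition gives
\[
0\le\gamma^2=H^4-2\delta\,zH^2,
\]
which is the second inequality.

If $H^4=0$, then $zH^2=0$ and $\gamma^2=0$. Hence $\gamma$ is orthogonal to all of $A^\perp$. The class
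$Hh$ belongs to $A^\perp$, so $\gamma Hh=0$. This is the last assertion.
\end{proof}

\section{Identification of the moduli curve}\label{proofMT}

The curves of Theorem \ref{main} provide obvious rational sections of the models, which we call
\emph{standard}. A line $\ell\in\tau(X)$ gives the section $\sigma\mapsto\ell\cap S_\sigma$ of $\SSS$. For
$X\neq X_8$, a point $w\in\Gamma$ gives the section $\{w\}\times B$ of $\check\SSS$. For $X=X_8$, a point of
$\Gamma$ over a quadric $q$ of rank 6 gives the section $t=\sqrt c\,\sigma(x_q)$ of $\check\SSS$ over
$\{q\}\times B$.

\begin{proposition}\label{standard}
For general $m\in M$, the section $s_m$ is standard. Moreover, for all but finitely many $\sigma\in B$, the
map $\phi$ is defined at $F_{m,\sigma}$ and sends it to a smooth point of $\YYY$.
\end{proposition}

\begin{proof}
By Proposition \ref{height} and \eqref{numbers}, the integer $zH^2$ lies between $0$ and $\frac12$, so it is
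zero. Thus $\psi$ maps every component of $C_m$ to a curve or a point. Note also that $Hh$ is nonnegative on
$s_m$, and positive on each vertical component because $H$ is $\pi$-ample.

We show in each case that $C_m=s_m$, that $s_m$ is standard, and that it meets $\Sing\YYY$ in a finite set.
This suffices by Lemma \ref{fibers}(i), since $s_m\to B$ is an isomorphism outside finitely many points.

\smallskip
\emph{First case: $\YYY=\SSS$.} Here $zHh=1$. If $\psi(s_m)$ is a point, it is a base point of the net, and
this happens for only finitely many $m$. Otherwise $s_mHh\ge1$. Then equality holds and there are no vertical
components. The curve $\psi(s_m)$ has degree 1, so it is a line $\ell$, and $s_m$ is the standard section of
$\ell$. The fourfold $\SSS$ is smooth.

\smallskip
\emph{Second case: $\YYY=\check\SSS$ and $X\neq X_8$.} The map $\psi$ is an isomorphism away from
$\Gamma\times B$, so $C_m\subset\Gamma\times B$. As $\Gamma$ is not rational, there are no vertical components,
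and the map $B\dashrightarrow\Gamma$ given by $s_m$ is constant. The fourfold $\check\SSS$ is smooth along
$\Gamma\times B$.

\smallskip
\emph{Third case: $\YYY=\check\SSS$ and $X=X_8$.} Here $zHh=0$. So there are no vertical components, and
$\psi(s_m)$ is a point $q\in\Pi$. The existence of the section means that $q^\vee|_B$ is the square of a linear
form. Hence $q\in\Delta$ by (G1). For general $m$, the quadric $q$ is general in a component of $\Delta$, and
$s_m$ is standard.

The double cover $\check\SSS$ is smooth at the points of $s_m$ with $\sigma(x_q)\neq0$. Suppose that
$\sigma(x_q)=0$ and $q|_\sigma$ has rank 5. Then the derivative of $q^\vee(\sigma)$ in the direction of a quadric
$q'\in\Pi$ is a nonzero multiple of $q'(x_q)$. It is nonzero for some $q'$, because $x_q\notin X$. So
$\check\SSS$ is smooth at these points as well. By (G2), only finitely many $\sigma$ remain.
\end{proof}

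It remains to see that the section $s_m$ determines the sheaf $E_m$.

\begin{lemma}\label{purity}
Let $W$ be a smooth variety over $B$, and let $\FFF,\FFF'$ be $W$-flat families of simple sheaves on
$\SSS\times_BW$. Suppose that they are locally isomorphic over the complement of a closed subset $T\subset W$ of
codimension at least $2$. Then $\FFF'\simeq\FFF\otimes\LLL$ for a line bundle $\LLL$ on $W$.
\end{lemma}

\begin{proof}
Let $\LLL$ and $\LLL'$ be the direct images on $W$ of $\mathcal Hom(\FFF,\FFF')$ and
$\mathcal Hom(\FFF',\FFF)$. By flatness, each is the dual of a coherent sheaf \cite[Section 1]{AK}. So they are
reflexive of rank 1, hence invertible. The composition map $\LLL\otimes\LLL'\to\OOO_W$ is an isomorphism outside
$T$, and therefore everywhere. Thus local generators of $\LLL$ are isomorphisms.
\end{proof}

\begin{proposition}\label{inj}
If $m,m'$ satisfy the conclusion of Proposition \ref{standard} and $s_m=s_{m'}$, then $m=m'$.
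\end{proposition}

\begin{proof}
Let $\UUU^\circ$ be the open subspace on which $\phi$ is defined and takes values in the smooth locus of $\YYY$.
The map $\phi$ is \'etale on $\UUU^\circ$, and we first show that it is an open immersion there.

The space $W=\UUU^\circ\times_\YYY\UUU^\circ$ is smooth of dimension 4, and the diagonal is open in it. Its
complement $T$ lies over $B\setminus B_0$. Each fiber $W_\sigma$ is \'etale over $Y_\sigma$, so the diagonal is
dense in $W_\sigma$ by Lemma \ref{fibers}(ii). Hence $\dim T\le2$. Apply Lemma \ref{purity} to the two
tautological families on \'etale charts of $W$. It shows that the two projections $W\to\UUU^\circ$ coincide, as
required.

Consequently $j_m=j_{m'}$ outside a finite subset of $B$. Let $\rho:\SSS\to X$ be the projection. Lemma
\ref{purity}, applied now with $W=B$, gives
\[
\rho^*E_{m'}\simeq\rho^*E_m\otimes\OOO_B(a)
\]
for some integer $a$. A general fiber of $\rho$ is a line of $B$, on which both pullbacks are trivial of positive
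rank. So $a=0$.

For any torsion-free sheaf $E$ on $X$, the exact sequence
\[
0\to E(K_X)\boxtimes\OOO_B(-1)\to E\boxtimes\OOO_B\to\rho^*E\to0
\]
on $X\times B$ shows that $\rho_*\rho^*E=E$. Therefore $E_m\simeq E_{m'}$, and $m=m'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C$ be the reduced curve underlying $\tau(X)$ if $\YYY=\SSS$, and underlying $\Gamma(X)$ if
$\YYY=\check\SSS$. By Proposition \ref{standard}, for general $m$ the section $s_m$ is the standard section of a
point $\iota(m)\in C$. This point is unique; for a line, it is recovered as $\psi(s_m)$. The equality of two
rational sections is a constructible condition on $M\times C$, so $\iota$ is a rational map. It is generically
injective by Proposition \ref{inj}. Hence it maps $M$ birationally onto an irreducible component of $C$.
\end{proof}

\end{document}
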